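\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{2^\omega}
\newcommand{\BS}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\BP}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\concat}{{}^\smallfrown}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\pot}{\operatorname{pot}}
\newcommand{\ab}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}

\title[Wadge classes of groups and equivalence relations]{The Wadge classes of Borel groups and Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Wadge classes of Borel subgroups of Polish groups and the potential Wadge classes of Borel equivalence relations. We also classify the zero-dimensional Borel groups up to homeomorphism. A non-Polish zero-dimensional Borel space carries a topological group structure if and only if it is homogeneous, meager, and homeomorphic to its square. This completes work of van Engelen, who treated the spaces of ambiguous class two and the Borel ideals.
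\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraic structure and complexity}
Algebraic structure often restricts the topological complexity of a set. A $G_\delta$ subgroup of a Polish group is closed, and a $G_\delta$ equivalence relation is smooth. The finest scale on which to look for such restrictions is the Wadge hierarchy. Write $\N=\omega^\omega$. The \emph{Wadge class} of a Borel subset $A$ of a Polish space $X$ is
$$[A]=[A]_X=\{\varphi^{-1}(A): \varphi:\N\to X\text{ is continuous}\}.$$
For a Borel equivalence relation $E$ on $X$, the \emph{potential class} $\pot(E)$, introduced by Louveau \cite{Lo94}, is the least class $[E]_{X\times X}$ obtainable by giving $X$ another Polish topology with the same Borel sets. We consider three problems.
\begin{itemize}
\item[(i)] Which Wadge classes are classes of Borel subgroups of Polish groups?
\item[(ii)] Which are potential classes of Borel equivalence relations?
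\item[(iii)] Which zero-dimensional Borel spaces are homeomorphic to topological groups?
\end{itemize}

Each has been answered under additional hypotheses. For (i), the complexity of Polishable subgroups was analyzed by Farah and Solecki \cite{FS} and Lupini \cite{Lu}. For (ii), Hjorth, Kechris and Louveau \cite{HKL98} found all potential classes of relations induced by closed subgroups of $S_\infty$.

Problem (iii) arose from van Engelen's classification of the homogeneous zero-dimensional Borel spaces \cite{vE86}. He solved it for $\mathbf\Delta^0_3$ spaces in \cite{vE90}. In \cite{vE94} he treated the groups which are Borel ideals on $\omega$. There he identified the condition $X\cong X\times X$ as the decisive one and listed the Wadge classes of ideals. The results on ideals have since been extended beyond the Borel sets \cite{MZ,Me}. To our knowledge, all three problems have remained open in general.

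\subsection{Results}
One family of classes answers all three.

\begin{defn}
A Borel Wadge class $\Gamma$, other than $\{\emptyset\}$ and $\{\N\}$, is \emph{stable} if
\begin{enumerate}
\item $\Gamma$ is not closed under complements,
\item $\Gamma$ is closed under finite intersections, and
\item $\bigcup_n(A_n\cap F_n)\in\Gamma$ whenever each $A_n\in\Gamma$ and the $F_n$ are pairwise disjoint closed sets.
\end{enumerate}
\end{defn}

Examples are $\BS\xi$ for $\xi\geq2$ and $\BP\xi$ for $\xi\geq 3$. The \emph{join} of countably many Wadge classes is the least Wadge class containing them.

\begin{thm}\label{thm:groups}
The Wadge classes of the non-closed Borel subgroups of Polish groups are exactly the stable classes. Each is the class of a subgroup of $\mathbb Z_2^\omega$.
\end{thm}

\begin{thm}\label{thm:eq}
The potential classes of the non-smooth Borel equivalence relations are exactly the joins of nonempty countable families of stable classes.
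\end{thm}

\begin{thm}\label{thm:top}
For a zero-dimensional Borel space $X$ which is not Polish, the following are equivalent.
\begin{enumerate}
\item $X$ is homeomorphic to a topological group.
\item $X$ is homogeneous, meager in itself, and homeomorphic to $X\times X$.
\item $X$ is homeomorphic to a subgroup of $\mathbb Z_2^\omega$.
\end{enumerate}
Moreover, every infinite zero-dimensional Borel group is homeomorphic to its square.
\end{thm}

We also show that the stable classes are the classes of Borel ideals together with one more, the differences of two $F_\sigma$ sets. So the list in \cite{vE94} makes these theorems explicit.

The method has parallels in the work of Day, Downey and Westrick \cite{DDW} on truth-table reducibility for discontinuous functions. We explain the connection next.

\section{Motivations for the proof}

\subsection{An imperfect conjunction}
Suppose that we want to know whether $x$ and $y$ both belong to a subgroup $G$, and may put one query to $G$. For an ideal we would ask about $x\cup y$. For a group the obvious query is $xy$. The reply is right whenever at least one of $x,y$ lies in $G$, but it may be wrong when neither does. The same happens if $C$ is a class of an equivalence relation $E$, and we test whether $x,y\in C$ by asking whether $xEy$. In both cases we obtain only the following property.

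\begin{defn}
A class $\Gamma$ is \emph{closed under covering intersections} if $A\cap B\in\Gamma$ whenever $A,B\in\Gamma$ and $A\cup B=\N$.
\end{defn}

We make no attempt to repair the query. Instead we prove that a Wadge class with this property is closed under all finite intersections (Theorem \ref{thm:cover}).

\subsection{Questions with two correct answers}
In \cite{DDW}, a bit of information about a real function $f$ is a reply to ``is $f(x)<p$?'', where both replies are accepted if $f(x)$ is near $p$. Such a question is given by two sets which cover the space and may overlap. Day, Downey and Westrick compare these questions by games, combine them by truth tables, and measure them by derivation sequences. Among the Baire 1 functions, they find that closure under truth tables occurs at the Bourgain ranks $\omega^\xi$.

We consider such closure throughout the Wadge hierarchy. Given $\Gamma$, take the largest class $\A\subseteq\Gamma$ which is closed under truth tables. There is a largest class $\Theta$ whose questions all have answers in $\A$, so closure properties of $\Theta$ can be proved by combining answers. If $\Gamma$ is closed under covering intersections, it cannot lie far above $\Theta$, since it would then contain every truth-table combination of sets in $\Theta$.

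The existence of $\Theta$ rests on the separation theorem of Steel and Van Wesep, which Kihara \cite{Ki} has also used to study the reducibilities of \cite{DDW}. The first two closure properties of $\Theta$ (Lemma \ref{lem:SVW}) are due to Steel and Van Wesep as well.

\section{Preliminaries}

\subsection{Notation}
Spaces are separable, metrizable and nonempty. A \emph{Borel space} is a Borel subspace of a Polish space. Our general reference is \cite{Ke}. We write $N_s$ for the basic clopen subset of $\N$ given by a string $s$, and $\neg A$ for the complement of $A$.

A \emph{pointclass} is a nonempty family of Borel subsets of $\N$ closed under continuous preimages. The dual $\check\Phi$ of $\Phi$ consists of the complements of its members, and $\Phi$ is \emph{selfdual} if $\Phi=\check\Phi$. The classes $\{\emptyset\}$ and $\{\N\}$ are \emph{trivial}. We put
$$\Phi\wedge\Psi=\{A\cap B:A\in\Phi,\ B\in\Psi\},$$
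and define $\Phi\vee\Psi$ in the same way with unions.

A subset $A$ of a Polish space $X$ is \emph{in} $\Phi$ if $[A]_X\subseteq\Phi$. Every zero-dimensional Polish space is homeomorphic to a closed subset of $\N$, and nonempty closed subsets of $\N$ are retracts. So in zero-dimensional spaces this has the usual meaning for the usual classes.

Let $S_1(\Phi)$ consist of the sets $\bigcup_n(A_n\cap F_n)$ with $A_n\in\Phi$ and the $F_n$ pairwise disjoint and clopen. Define $S_2(\Phi)$ in the same way with the $F_n$ closed. Both operations are idempotent. A countable family of closed (clopen) subsets of $\N$ has a countable disjoint refinement by closed (clopen) sets with the same union. Hence $\BS k\subseteq S_k(\Phi)$ if $\N\in\Phi$. Taking complements piece by piece shows that
\begin{equation}\label{eq:dual}
\text{the dual of }S_k(\Phi)\text{ is contained in }S_k(\check\Phi)\vee\BP k\qquad(k=1,2).
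\end{equation}

A pointclass is \emph{local} if it contains every set which agrees with a member of the class on each piece of a countable clopen partition of $\N$. Wadge classes are local, because reductions can be glued along such a partition.

\subsection{Wadge theory}
The following results are usually stated under the axiom of determinacy. For Borel sets they follow from Borel determinacy. Parts (1)--(3) are due to Wadge, Martin, and Steel and Van Wesep respectively; see \cite{VWa}. For (4), see \cite{VWb,St81a}, and \cite{LSR} for Borel classes.

\begin{fact}\label{fact:W}
\leavevmode
\begin{enumerate}
\item (Wadge's lemma) For pointclasses $\Phi,\Psi$, either $\Phi\subseteq\Psi$ or $\check\Psi\subseteq\Phi$. In particular, $\Phi=[A]$ for every $A\in\Phi\setminus\check\Phi$.
\item Proper inclusion of Wadge classes is well-founded.
\item If $A\subseteq\N$ and $[A]$ is selfdual, then $\N$ can be partitioned into sets $N_s$ for which $[A\cap N_s]_{N_s}$ is non-selfdual, and so properly contained in $[A]$.
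\item If $\Gamma$ is nontrivial and non-selfdual, then exactly one of $\Gamma,\check\Gamma$ has the separation property: any two disjoint members are separated by a set in $\Gamma\cap\check\Gamma$.
\end{enumerate}
\end{fact}

\begin{defn}
A Wadge class $\Gamma$ \emph{drops} if for every $A\in\Gamma$ and every $a\in A$ there is $s\prec a$ with $[A\cap N_s]_{N_s}\subsetneq\Gamma$.
\end{defn}

Only points of $A$ are considered here. By Fact \ref{fact:W}(3), selfdual Wadge classes drop.

\subsection{Representations}
Let $X$ be Polish, with a complete metric. Choose nonempty open sets $V_s$ for $s\in\omega^{<\omega}$ such that $V_\emptyset=X$, $V_s=\bigcup_nV_{s\concat n}$, $\overline{V_{s\concat n}}\subseteq V_s$, and $V_{s\concat n}$ has diameter at most $2^{-|s|}$. Let $\delta(a)$ be the point of $\bigcap_nV_{a\restrict n}$. Then $\delta$ is continuous and $\delta(N_s)=V_s$, so $\delta$ is open.

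Every continuous map $\N\to V_s$ lifts through $\delta$ to a continuous map $\N\to N_s$, by successively refining open covers to clopen partitions. So for Borel $A\subseteq X$,
$$[A\cap V_s]_{V_s}=[\delta^{-1}(A)\cap N_s]_{N_s}.$$
In particular, $[A]_X$ is the Wadge class of a subset of $\N$. We will use two further consequences.
\begin{itemize}
\item If $[A]_X$ drops, then each point of $A$ has an open neighborhood $V$ with $[A\cap V]_V\subsetneq[A]_X$.
\item If $[A]_X\subseteq\BP2$, then $A$ is a continuous open image of a Polish space, and so is Polish \cite[8.19]{Ke}.
\end{itemize}

\subsection{Partial maps}
By a \emph{partial map} we mean a continuous map whose domain is a $G_\delta$ subset of $\N$. If $a\in\N$ has infinitely many nonzero entries, let $\rho(a)$ be obtained by deleting the zeros and subtracting $1$ from the other entries. Every partial map into $\N$ is induced by a monotone map on strings \cite[2.6]{Ke}. It therefore has the form $\rho\circ\psi$, with the same domain, for a total continuous $\psi$.

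The following standard fact is an application of the separation game used in \cite{DDW}.

\begin{lemma}\label{lem:ext}
Let $\Gamma$ be a non-selfdual Wadge class and let $P\subseteq\N$ be $G_\delta$. If $B$ is in $\Gamma$ as a subset of the space $P$, then $B=B'\cap P$ for some $B'\in\Gamma$.
\end{lemma}
\begin{proof}
Let $\Gamma=[A]$ with $A\subseteq\N$. Players I and II alternately build $x,a\in\N$, and II wins if $a\in\dom\rho$ and $x\in A\Leftrightarrow\rho(a)\notin A$. Since $\Gamma$ is non-selfdual, II has no winning strategy. A winning strategy for I gives a total continuous $k$ with $k(a)\in A\Leftrightarrow\rho(a)\in A$ for all $a\in\dom\rho$.

Now $B$ is the preimage of $A$ under a continuous map on $P$, which we write as $\rho\circ\psi$. Take $B'=(k\circ\psi)^{-1}(A)$.
\end{proof}

Applying this to a copy of $\N$ inside $\C$, we see that every non-selfdual Wadge class is $[A]_{\C}$ for some $A\subseteq\C$.

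\section{Properties of the class above an algebra}\label{sec:theta}

\begin{defn}
A \emph{question in} $\Phi$ is a pair $(A,B)$ of members of $\Phi$ with $A\cup B=\N$. An \emph{answer} to it is a set $S$ with $S\subseteq A$ and $\neg S\subseteq B$. An \emph{algebra} is a pointclass which contains the clopen sets and is closed under complements and finite unions.
\end{defn}

Throughout this section, $\A$ is a local algebra which omits some Borel set.

\begin{lemma}\label{lem:theta}
There is a non-selfdual Wadge class $\Theta$ such that
\begin{enumerate}
\item $\Theta\cap\check\Theta=\A$, and no pointclass lies strictly between $\A$ and $\Theta$;
\item a pointclass $\Phi$ is contained in $\Theta$ if and only if every question in $\Phi$ has an answer in $\A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a Borel set $A\notin\A$ with $[A]$ minimal. By locality and Fact \ref{fact:W}(3), $[A]$ is non-selfdual. Minimality gives $[A]\cap[\neg A]\subseteq\A$, and Wadge's lemma gives the reverse inclusion. Let $\Theta$ be whichever of $[A],[\neg A]$ lacks the separation property. Every set in $\Theta\setminus\A$ generates $\Theta$, which proves (1).

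Answering a question amounts to separating the complements of its two sets. So every question in $\Theta$ has an answer in $\A$, while some question in $\check\Theta$ has none. If $\Phi\not\subseteq\Theta$ then $\check\Theta\subseteq\Phi$, and (2) follows.
\end{proof}

We keep this $\Theta$ fixed. The next lemma is due to Steel \cite{St81b} and Van Wesep \cite{VWb}. We include the short proofs.

\begin{lemma}\label{lem:SVW}
The class $\Theta$ is closed under finite intersections. Every finite union of sets in $\Theta$ is a finite disjoint union of sets in $\Theta$.
\end{lemma}
\begin{proof}
Let $(A_0\cap A_1,B_0\cap B_1)$ be a question with $A_i,B_j\in\Theta$. Each $(A_i,B_j)$ is a question, and has an answer $S_{ij}\in\A$. The truth-table combination $\bigcap_i\bigcup_jS_{ij}$ answers the original question. By Lemma \ref{lem:theta}, $\Theta\wedge\Theta\subseteq\Theta$.

Fix disjoint $C,D\in\Theta$ which no set in $\A$ separates. Given $A,B\in\Theta$, consider the game in which I plays $x$, II plays $y$, and II wins if
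$$x\notin A\cup B,\quad\text{or}\quad (x,y)\in A\times C,\quad\text{or}\quad(x,y)\in B\times D.$$
A winning strategy for I would give a continuous $h:\N\to A\cup B$ with $h(C)\cap A=\emptyset$ and $h(D)\cap B=\emptyset$. Then an answer in $\A$ to the question $(h^{-1}(B),h^{-1}(A))$ would separate $C$ from $D$. So II has a winning strategy, which gives a continuous map $k$.

The sets $A\cap k^{-1}(C)$ and $B\cap k^{-1}(D)$ are disjoint members of $\Theta$ with union $A\cup B$. Given finitely many sets, shrink each pair in turn in this way.
\end{proof}

To assemble infinitely many answers, we use a derivation sequence in the sense of \cite{DDW}.

\begin{lemma}\label{lem:glue}
Suppose that $S_1(\A)=\A$.
\begin{enumerate}
\item If closed sets $C_n$ cover $\N$, and $S$ agrees on each $C_n$ with some $A_n\in\A$, then $S\in\A$.
\item If $A,B\in\Theta$ cover a $G_\delta$ set $P$, then there is $S\in\A$ with $S\cap P\subseteq A$ and $P\setminus S\subseteq B$.
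\end{enumerate}
\end{lemma}
\begin{proof}
(1) Note that $\A$ contains all open and closed sets. Put $P^0=\N$, take intersections at limits, and let
$$P^{\nu+1}=P^\nu\setminus\bigcup\{U\text{ open}:P^\nu\cap U\subseteq C_n\text{ for some }n\}.$$
By the Baire category theorem, the sequence reaches $\emptyset$ at a countable stage. We show by induction that $S\setminus P^\nu\in\A$.

At a successor step, write the open set being removed as a disjoint union of clopen sets $U_i$ with $P^\nu\cap U_i\subseteq C_{n_i}$. Then
$$S\cap(P^\nu\setminus P^{\nu+1})=P^\nu\cap\bigcup_i(A_{n_i}\cap U_i)\in\A.$$
At a limit $\lambda$, write $\neg P^\lambda$ as a disjoint union of clopen sets, each missing some earlier $P^\nu$. This shows that $S\setminus P^\lambda\in S_1(\A)=\A$.

(2) Assume $P\neq\emptyset$, and choose continuous maps $i:P\to\N$ and $r:\N\to P$ with $r\circ i$ the identity. Let $T\in\A$ answer the question $(r^{-1}(A),r^{-1}(B))$. It suffices to find $S\in\A$ with $S\cap P=i^{-1}(T)$.

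By Fact \ref{fact:W}(3), there is a clopen partition of $\N$ on each piece of which $T$ is in a non-selfdual Wadge class contained in $\A$. (If $[T]$ is non-selfdual, one piece suffices.) Hence $P$ is covered by disjoint clopen sets $U_n\subseteq\N$ such that $i^{-1}(T)\cap U_n$ is in such a class as a subset of $P\cap U_n$. Lemma \ref{lem:ext} extends it to a set $T_n\in\A$. Take $S=\bigcup_n(T_n\cap U_n)$.
\end{proof}

\begin{prop}\label{prop:S}
\leavevmode
\begin{enumerate}
\item $S_1(\A)$ is $\A$ or $\Theta$.
\item If $S_1(\A)=\A$, then $S_2(\A)$ is $\A$ or $\Theta$, and $S_2(\Theta)=\Theta$.
\item If $S_1(\A)=\A$ and $\BS2\subseteq\A$, then $\Theta\vee\BS2=\Theta$.
\end{enumerate}
\end{prop}
\begin{proof}
In each case we apply Lemma \ref{lem:theta}. Consider a question
\begin{equation}\label{eq:question}
A=\bigcup_n(A_n\cap F_n),\qquad B=\bigcup_m(B_m\cap F'_m)
\end{equation}
in $S_k(\A)$. The sets $F_n,F'_m$ together cover $\N$. Refine this cover to a countable partition into clopen sets if $k=1$, or closed sets if $k=2$. Let $S$ agree with $A_n$ on the pieces assigned to $F_n$, and with $\neg B_m$ on those assigned to $F'_m$. Then $S$ is an answer. It lies in $\A$ by locality if $k=1$, and by Lemma \ref{lem:glue}(1) if $k=2$ and $S_1(\A)=\A$. This proves (1) and the first claim of (2).

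If $S_2(\A)=\Theta$, then $S_2(\Theta)=\Theta$ by idempotence. Suppose instead that $S_2(\A)=\A$, so that $\BS2\subseteq\A$. Let \eqref{eq:question} now be a question in $S_2(\Theta)$. The sets $A_n,B_m$ cover $F_n\cap F'_m$. Let $S_{nm}$ be given by Lemma \ref{lem:glue}(2) for this cover. Then
$$\bigcup_{n,m}(S_{nm}\cap F_n\cap F'_m)\ \cup\ \neg\bigcup_mF'_m$$
is an answer in $\A$. This completes (2).

For (3), let $(A\cup F,B\cup F')$ be a question with $A,B\in\Theta$ and $F,F'\in\BS2$. Apply Lemma \ref{lem:glue}(2) to $P=\neg(F\cup F')$ to get $S$. Then $F\cup(S\cap P)$ is an answer in $\A$.
\end{proof}

\section{Characterization of closure under covering intersections}\label{sec:cover}

Let $\Gamma$ be a nontrivial Wadge class. By Wadge's lemma, the algebras are linearly ordered by inclusion. So the union of those contained in $\Gamma$ is the largest algebra $\A\subseteq\Gamma$. It is local, since the sets glued from members of $\A$ along clopen partitions again form an algebra contained in $\Gamma$. Let $\Theta$ be the class associated to $\A$ in Section \ref{sec:theta}.

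\begin{thm}\label{thm:cover}
If $\Gamma$ is closed under covering intersections, then one of the following holds.
\begin{enumerate}
\item $\Gamma=\A$ or $\Gamma=\Theta$.
\item $\Theta$ is closed under finite unions, and $\Gamma=\check\Theta$ or $\Gamma=\Theta\wedge\check\Theta$.
\end{enumerate}
In particular, $\Gamma$ is closed under all finite intersections.
\end{thm}
\begin{proof}
The hypothesis says that $\check\Gamma$ is closed under finite disjoint unions. Let $\mathcal B$ be the algebra of finite Boolean combinations of sets in $\Theta$. It is selfdual and properly contains $\A$, so $\mathcal B\not\subseteq\check\Gamma$.

If $\Theta\not\subseteq\check\Gamma$, then $\A\subseteq\Gamma\subseteq\Theta$ by Wadge's lemma, and (1) holds. Assume from now on that $\Theta\subseteq\check\Gamma$.

Let $\Sigma$ be the class of finite unions of sets in $\Theta$. By Lemma \ref{lem:SVW}, $\Sigma\subseteq\check\Gamma$, and $\Sigma$ is closed under finite unions and intersections. If $\Sigma\neq\Theta$, then $\check\Theta\subseteq\Sigma$ by Wadge's lemma. This gives $\mathcal B\subseteq\Sigma\subseteq\check\Gamma$, a contradiction. So $\Theta$ is closed under finite unions.

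If $\check\Theta\not\subseteq\check\Gamma$, then $\Gamma\subseteq\check\Theta$, and our assumption gives $\Gamma=\check\Theta$.

Otherwise $\check\Gamma$ contains both $\Theta$ and $\check\Theta$. For $A,B\in\Theta$, the set $A\cup\neg B$ is the disjoint union of $A\cap B$ and $\neg B$, and so belongs to $\check\Gamma$. Thus $\Theta\wedge\check\Theta\subseteq\Gamma$. On the other hand, the rows of a truth table express each member of $\mathcal B$ as a finite disjoint union of sets in $\Theta\wedge\check\Theta$. So $\Theta\wedge\check\Theta\not\subseteq\check\Gamma$, and Wadge's lemma gives $\Gamma\subseteq\Theta\wedge\check\Theta$.

In each of the four cases, $\Gamma$ is closed under finite intersections.
\end{proof}

Call a stable class $\Gamma$ \emph{large} if $\BP2\subseteq\Gamma$ and $\Gamma\vee\BS2=\Gamma$. The classes $\BS2$ and $\BS2\wedge\BP2$ are stable but not large. For the stability of the second, note that for disjoint closed sets $F_n$,
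$$\bigcup_n\bigl((A_n\setminus B_n)\cap F_n\bigr)=\bigcup_n(A_n\cap F_n)\setminus\bigcup_n(B_n\cap F_n).$$

\begin{thm}\label{thm:nodrop}
If a nontrivial Wadge class $\Gamma$ is closed under covering intersections and does not drop, then $\Gamma$ is $\BP1$, $\BP2$, $\BS2$, $\BS2\wedge\BP2$, or a large stable class.
\end{thm}
\begin{proof}
Since $\Gamma$ does not drop, it is non-selfdual, so $\Gamma\neq\A$.

First we observe that if $\Theta=S_k(\A)$, then either $\Theta=\BS k$, or else $\BP k\subseteq\Theta$ and $\Gamma=\Theta$. Indeed, $\BS k\subseteq\Theta$, and if $\BP k\not\subseteq\Theta$ then Wadge's lemma gives equality. If $\BP k\subseteq\Theta$, then $\check\Theta\subseteq\Theta\vee\Theta$ by \eqref{eq:dual}. So $\Theta$ is not closed under finite unions, and $\Gamma=\Theta$ by Theorem \ref{thm:cover}.

By Proposition \ref{prop:S}, there are three cases.

\emph{Case 1: $S_1(\A)=\Theta$.} Near each of its points, a set in $\Theta$ agrees with a set in $\A$. So $\Theta$ drops, and $\Gamma\ne\Theta$. By the observation, $\Theta=\BS1$. The class $\BS1\wedge\BP1$ drops too, because its members are closed near each of their points. Hence $\Gamma=\BP1$.

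\emph{Case 2: $S_1(\A)=\A$ and $S_2(\A)=\Theta$.} If $\Theta=\BS2$, then $\Gamma$ is $\BS2$, $\BP2$ or $\BS2\wedge\BP2$. Otherwise $\Gamma=\Theta$ contains both $\BS2$ and $\BP2$, so $\BS2\subseteq\A$. Then $\Gamma$ is stable and large by Proposition \ref{prop:S}.

\emph{Case 3: $S_2(\A)=\A$.} Now $\A$ contains $\BS2$ and $\BP2$. By Proposition \ref{prop:S}, $\Theta$ is closed under $S_2$ and under unions with $\BS2$ sets. This suffices if $\Gamma=\Theta$. If not, then $\Theta$ is closed under finite unions, and \eqref{eq:dual} gives $S_2(\check\Theta)=\check\Theta$. Also $\check\Theta\vee\BS2=\check\Theta$ by Lemma \ref{lem:SVW}. Both closure properties pass from $\Theta$ and $\check\Theta$ to $\Theta\wedge\check\Theta$. So $\Gamma$ is again stable and large.
\end{proof}

\section{Characterization of the classes of Borel subgroups}\label{sec:groups}

The two propositions of this section prove Theorem \ref{thm:groups}.

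\begin{prop}\label{prop:sub}
If $G$ is a non-closed Borel subgroup of a Polish group $H$, then $[G]_H$ is stable and does not drop.
\end{prop}
\begin{proof}
Let $\Gamma=[G]_H$. If $A=\varphi^{-1}(G)$ and $B=\psi^{-1}(G)$ cover $\N$, then
$$A\cap B=\{a:\varphi(a)\psi(a)\in G\}.$$
So $\Gamma$ is closed under covering intersections.

Let $V$ be an open set meeting $G$. Since $G$ is not closed, it is not open, so there is $v\in V\setminus G$. The sets $gV$ for $g\in G$, together with $H\setminus\overline G$, cover $H$. Given a continuous $\varphi:\N\to H$, partition $\N$ into clopen sets, each mapped into one member of this cover. Replace $\varphi$ by $g^{-1}\varphi$ on a piece mapped into $gV$, and by the constant $v$ on a piece mapped into $H\setminus\overline G$. The new map takes values in $V$ and gives the same preimage of $G$. Thus $[G\cap V]_V=\Gamma$, and $\Gamma$ does not drop.

Polish subgroups of Polish groups are closed, so $\Gamma\not\subseteq\BP2$. Now apply Theorem \ref{thm:nodrop}.
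\end{proof}

For the converse we use the familiar device of generating a group from an independent Cantor set. We arrange for its complexity to survive on every comeager set, which will be needed in the next section.

Regard $\mathbb H=\mathcal P(2^{<\omega})$, with symmetric difference $+$, as a copy of $\mathbb Z_2^\omega$. For $y\in\C$ let $b_y=\{y\restrict n:n\in\omega\}$. The map $y\mapsto b_y$ is continuous, and the $b_y$ are linearly independent over $\mathbb Z_2$.

\begin{prop}\label{prop:real}
Let $\Gamma=[A_0]$ be stable, where $A_0\subseteq\C$. There is a subgroup $G\leq\mathbb H$ with $[G]=\Gamma$ and with the following property. For every dense $G_\delta$ set $D\subseteq\mathbb H$, there are $x\in\mathbb H$ and a continuous $k:\C\to D$ with $k^{-1}(x+G)=A_0$.
\end{prop}
\begin{proof}
If $y\in\C$ has infinitely many $1$'s, let $\pi(y)\in\C$ list the parities of their positions in order. By Lemma \ref{lem:ext}, there is $A\subseteq\C$ in $\Gamma$ with $A\cap\dom\pi=\pi^{-1}(A_0)$. Let $G$ be generated by $\{b_y:y\in A\}$. For distinct $y_1,\dots,y_n$, independence gives
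$$b_{y_1}+\dots+b_{y_n}\in G\iff y_1,\dots,y_n\in A.$$

Define the type of a finite set $F\subseteq\C$ to be $\{y\restrict m:y\in F\}$, where $m$ is least such that these restrictions are distinct. For a type $\{s_1,\dots,s_n\}$, the sums $\sum_ib_{y_i}$ with $y_i\succ s_i$ form a compact set, on which each $y_i$ depends continuously on the sum. These countably many compact sets are disjoint and cover $G$. On each of them, $G$ is a finite intersection of continuous preimages of $A$. So $G$ is in $S_2(\Gamma)=\Gamma$.

Now let $D=\bigcap_nD_n$ with each $D_n$ dense and open. We choose numbers $m_n$, sets $x_n\subseteq2^{<m_n}$, and strings $e_s\in2^{m_n}$ for $s\in2^n$, starting with $m_0=0$.

Suppose stage $n$ is given. For $s\in2^n$ and $i<2$, let $y_{s\concat i}\in\C$ extend $e_s$ with exactly one further $1$, placed at whichever of $m_n,m_n+1$ has parity $i$. The set
$$O=\bigcap_{t\in2^{n+1}}(D_n+b_{y_t})$$
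is dense and open. Choose $m_{n+1}\geq m_n+2$ and $x_{n+1}$, with $x_{n+1}\cap2^{<m_n}=x_n$, so that $O$ contains every $z$ with $z\cap2^{<m_{n+1}}=x_{n+1}$. Put $e_t=y_t\restrict m_{n+1}$.

Let $x=\bigcup_nx_n$, $e(u)=\bigcup_ne_{u\restrict n}$, and $k(u)=x+b_{e(u)}$. For $t=u\restrict(n+1)$, the set $k(u)+b_{y_t}$ agrees with $x$ on $2^{<m_{n+1}}$, so $k(u)\in D_n$. Since $\pi(e(u))=u$, we have
$$k(u)\in x+G\iff e(u)\in A\iff u\in A_0.$$
This also shows that $\Gamma\subseteq[G]$.
\end{proof}

\section{Characterization of the potential classes}

Countably many Polish topologies with the same Borel sets have a common zero-dimensional Polish refinement \cite[\S13]{Ke}. Together with well-foundedness, this shows that $\pot(E)$ exists and is attained in a zero-dimensional topology.

We need two known results. The first is the boldface form of Louveau's theorem that a Borel set in a Wadge class has a code for that class which is hyperarithmetic in the data; see also \cite{KS}.

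\begin{fact}[Louveau \cite{Lo83}]\label{fact:L}
Let $\Gamma$ be a nontrivial non-selfdual Borel Wadge class, and let $X,Y$ be zero-dimensional Polish spaces. If every section $B_x$ of a Borel set $B\subseteq X\times Y$ is in $\Gamma$, then $B$ is in $\Gamma$ for some finer Polish topology on $X$.
\end{fact}

\begin{fact}[Harrington, Kechris and Louveau \cite{HKL90}]\label{fact:HKL}
A Borel equivalence relation $E$ is smooth if and only if $\pot(E)\subseteq\BP1$, if and only if $\pot(E)\subseteq\BP2$.
\end{fact}

\begin{lemma}\label{lem:pot}
If $\pot(E)$ is non-selfdual, then it is $\{\N\}$, $\BP1$, or stable.
\end{lemma}
\begin{proof}
Let $\Gamma=\pot(E)$, and fix a zero-dimensional topology in which $[E]=\Gamma$. Since $E\neq\emptyset$, we may assume that $\Gamma$ is nontrivial. If every $E$-class were in $\check\Gamma$, Fact \ref{fact:L} would give $\Gamma\subseteq\check\Gamma$. So some $E$-class $C$ satisfies $[C]=\Gamma$.

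If $A=\varphi^{-1}(C)$ and $B=\psi^{-1}(C)$ cover $\N$, then
$$A\cap B=\{a:\varphi(a)\mathrel E\psi(a)\}\in\Gamma.$$
So $\Gamma$ is closed under covering intersections.

Suppose that $\Gamma$ drops. Since $E$ contains the diagonal, every point has an open neighborhood $U$ with $[E\cap U^2]_{U^2}\subsetneq\Gamma$. This class is then contained in $\check\Gamma$. The set $C\cap U$ is empty or a section of $E\cap U^2$. By locality, $C$ is in $\check\Gamma$, a contradiction.

Thus Theorem \ref{thm:nodrop} applies, and Fact \ref{fact:HKL} excludes $\BP2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
Let $E$ be a Borel equivalence relation on $X$. We claim that $X$ has a countable partition into nonempty Borel sets $X_n$ such that each $\Gamma_n=\pot(E\restrict X_n)$ is non-selfdual. Argue by induction on $\pot(E)$. If this class is non-selfdual, one piece suffices. Otherwise it drops. Working in a zero-dimensional topology which attains $\pot(E)$, and considering the diagonal as above, we partition $X$ into clopen sets on which the potential class is smaller. The induction hypothesis applies to these.

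Give each $X_n$ a zero-dimensional topology attaining $\Gamma_n$, and give $X$ the sum topology. Put $\Gamma'_n=\Gamma_n$ if $\Gamma_n$ is stable, and $\Gamma'_n=\BP1$ otherwise. Each section of $E\cap(X\times X_n)$ is empty or a class of $E\restrict X_n$, and so is in $\Gamma'_n$ by Lemma \ref{lem:pot}.

Apply Fact \ref{fact:L} for each $n$ and pass to a common refinement. This shows that $\pot(E)$ is contained in the join of the $\Gamma'_n$. It also contains every $\Gamma_n$. If $E$ is not smooth, then some $\Gamma_n$ must be stable. Since stable classes contain $\BP1$, $\pot(E)$ is then the join of the stable $\Gamma_n$.

Conversely, let $\Gamma$ be stable. Take $G$ from Proposition \ref{prop:real}, and let $E$ be its coset relation on $\mathbb H$. Clearly $\pot(E)\subseteq\Gamma$. If $\tau$ is any Polish topology on $\mathbb H$ with the same Borel sets, then the identity map into $(\mathbb H,\tau)$ is continuous on a dense $G_\delta$ set $D$ \cite[8.38]{Ke}. Take $x$ and $k$ for this $D$. The map $u\mapsto(x,k(u))$ is continuous into $(\mathbb H,\tau)^2$ and pulls $E$ back to $A_0$. So $\pot(E)=\Gamma$.

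The disjoint sum of countably many such relations has the join of their classes as its potential class. It is not smooth, by Fact \ref{fact:HKL}.
\end{proof}

Here is a concrete instance of the gaps that result.

\begin{cor}
If a Borel equivalence relation is potentially a finite Boolean combination of $\BS\xi$ sets, then it is potentially a difference of two $\BS\xi$ sets.
\end{cor}
\begin{proof}
By Theorem \ref{thm:eq} and Fact \ref{fact:HKL}, it suffices to consider a stable class $\Gamma$ consisting of such Boolean combinations. If $\Gamma\not\subseteq\BS\xi\wedge\BP\xi$, then $\BS\xi\vee\BP\xi\subseteq\Gamma$. By conjunctive normal form, $\Gamma$ then contains every finite Boolean combination of $\BS\xi$ sets. Since $\Gamma$ is generated by one set, the finite difference hierarchy over $\BS\xi$ would collapse.
\end{proof}

\section{Characterization of the zero-dimensional Borel groups}\label{sec:top}

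To pass from Wadge classes to homeomorphisms, we use the following results.

\begin{fact}[Steel \cite{St80}]\label{fact:Steel}
Let $\Gamma$ be a non-selfdual Borel Wadge class. Suppose that $\varphi^{-1}(A)\cup Q$ is in $\Gamma$ whenever $A\subseteq\C$ is in $\Gamma$, $\varphi$ is a continuous map from a cocountable subset of $\C$ to $\C$, and $Q\subseteq\C\setminus\dom\varphi$. Let $X,Y\subseteq\C$ be meager. If $X\cap U$ and $Y\cap U$ are in $\Gamma$ and not in $\check\Gamma$ for every nonempty clopen $U$, then $X$ and $Y$ are homeomorphic.
\end{fact}

Steel's hypothesis, that $\Gamma$ be reasonably closed, requires this closure for only one particular $\varphi$ and $Q$.

\begin{fact}[Sierpi\'nski, Alexandroff--Urysohn, van Mill; see \cite{vM,vE86}]\label{fact:low}
Let $X$ be a zero-dimensional space which is meager in itself.
\begin{enumerate}
\item If $X$ is countable, then $X\cong\Q$.
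\item If $X$ is $\sigma$-compact and has no nonempty countable open subset, then $X\cong\Q\times\C$.
\item If $X$ is a countable union of closed Polish subspaces and has no nonempty $\sigma$-compact open subset, then $X\cong\Q\times\N$.
\end{enumerate}
\end{fact}

For a Borel subset $X$ of a Polish space $Y$, let $\ab X$ consist of the preimages of $X$ under partial maps into $Y$. By Lavrentiev's theorem, $\ab X$ depends only on the homeomorphism type of $X$. If $X\subseteq\N$, then $\ab X=[\rho^{-1}(X)]$ is a Wadge class. It is immediate that $\BP2\subseteq\ab X$ and $\ab{X\times X}=\ab X\wedge\ab X$. By Lemma \ref{lem:ext},
\begin{equation}\label{eq:abs}
\ab X\subseteq\Gamma\wedge\BP2\quad\text{if $X$ is in the non-selfdual Wadge class $\Gamma$.}
\end{equation}

Call a zero-dimensional Borel space $X$ \emph{suitable} if it is homogeneous and meager in itself, and $\ab X$ is closed under covering intersections.

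\begin{lemma}\label{lem:suit}
If $X$ is suitable, then one of the following holds.
\begin{enumerate}
\item $\ab X=\BS2\wedge\BP2$, and $X$ is homeomorphic to $\Q$, $\Q\times\C$ or $\Q\times\N$.
\item $\ab X$ is a large stable class, and $X$ is homeomorphic to every suitable $Y$ with $\ab Y=\ab X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $X$ has no isolated points, we may take it to be dense in $\C$. It is then meager in $\C$. Put $\Gamma=\ab X$.

We claim that $\ab{X\cap U}=\Gamma$ for every nonempty clopen $U\subseteq\C$. By homogeneity, $X$ is covered by disjoint clopen sets $O_n\subseteq\C$ such that each $X\cap O_n$ is homeomorphic to an open subset of $X\cap U$. Let $\varphi$ be a partial map into $\C$. Then $\varphi^{-1}(X\cap O_n)=\psi_n^{-1}(X\cap U)$ for some partial map $\psi_n$, whose domain we may restrict to $\varphi^{-1}(O_n)$. The union of the $\psi_n$ is a partial map which pulls $X\cap U$ back to $\varphi^{-1}(X)$. This proves the claim.

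Suppose that $N_s$ meets $\rho^{-1}(X)$. Let $t$ be obtained from $s$ by deleting zeros and subtracting $1$ from the other entries. Then
$$[\rho^{-1}(X)\cap N_s]_{N_s}=\ab{X\cap N_t}=\Gamma.$$
So $\Gamma$ does not drop. Also, $\Gamma$ properly contains $\BP2$, as $X$ is not Polish. By Theorem \ref{thm:nodrop}, $\Gamma$ is $\BS2\wedge\BP2$ or is stable and large.

In the first case, $X$ is a countable union of closed Polish subspaces. If a nonempty open subset of $X$ is countable, or $\sigma$-compact, then so is $X$, by homogeneity. Fact \ref{fact:low} now gives (1).

In the second case, $\Gamma$ satisfies the closure hypothesis of Fact \ref{fact:Steel}, by \eqref{eq:abs} and largeness. Each $X\cap U$ is in $\Gamma$. If it were in $\check\Gamma$, then \eqref{eq:abs} would give
$$\Gamma=\ab{X\cap U}\subseteq\check\Gamma\wedge\BP2=\check\Gamma.$$
The same reasoning applies to $Y$, so Fact \ref{fact:Steel} gives (2).
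\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Clearly (3) implies (1). We show that each of (1) and (2) makes $X$ suitable, and that suitable spaces satisfy (2) and (3).

If (2) holds, then $\ab X=\ab X\wedge\ab X$, so $X$ is suitable. If (1) holds, regard $X$ as a dense Borel subgroup of its two-sided completion $H$, which is a Polish group. As $X\neq H$, Pettis' theorem shows that $X$ is meager in $H$, and hence in itself. Suppose that $\varphi^{-1}(X)$ and $\psi^{-1}(X)$ cover $\N$, where $\varphi,\psi$ are partial maps into $H$. Their intersection is the preimage of $X$ under the pointwise product of $\varphi$ and $\psi$, defined on $\dom\varphi\cap\dom\psi$. So $X$ is suitable.

Now let $X$ be suitable and let $\Gamma=\ab X$. Choose $G\leq\mathbb H$ with $[G]=\Gamma$. By \eqref{eq:abs}, $\ab G=\Gamma$. The group $G$ is not Polish, so it is suitable by the previous paragraph. The space $X\times X$ is suitable too, with class $\Gamma\wedge\Gamma=\Gamma$. In case (2) of Lemma \ref{lem:suit}, it follows that $X\cong X\times X\cong G$.

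In case (1), each of the three spaces is homeomorphic to its square. The finitely supported elements of $\mathbb Z_2^\omega$ form a copy of $\Q$, and the product of this group with $\mathbb Z_2^\omega$ is a copy of $\Q\times\C$. Finally, $G$ is not $\sigma$-compact, so $G\cong\Q\times\N$.

For the last sentence of the theorem, it remains to consider infinite zero-dimensional Polish groups. By the classical characterizations \cite[7.4, 7.7]{Ke}, such a group is homeomorphic to $\omega$, $\C$, $\omega\times\C$ or $\N$.
\end{proof}

We finish by comparing groups with ideals. An \emph{ideal} here is a proper ideal on a countably infinite set which contains the finite sets. It is a non-closed subgroup of a Cantor group, so if it is Borel then its class is stable. Realizing Wadge classes by ideals is the subject of \cite{vE94}; we give a direct argument for the form we need.

\begin{cor}
The classes of Borel ideals are exactly the stable classes other than $\BS2\wedge\BP2$. Every non-Polish zero-dimensional Borel group is homeomorphic to an ideal or to $\Q\times\N$.
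\end{cor}
\begin{proof}
The ideal $\mathrm{Fin}$ of finite sets has class $\BS2$. By Propositions \ref{prop:sub} and \ref{prop:real}, stable classes do not drop. So by Theorem \ref{thm:nodrop}, any stable $\Gamma$ other than $\BS2$ and $\BS2\wedge\BP2$ is large.

Write such a $\Gamma$ as $[A]$ with $A\subseteq\C$. Let $I$ be the ideal on $2^{<\omega}$ generated by the finite sets and the $b_y$ for $y\in A$. The map $y\mapsto b_y$ reduces $A$ to $I$. For $a\in\mathbb H$, let $a_s$ be the set of elements of $a$ extending $s$. The closed sets
$$K_m=\{a: a_s\text{ is a chain for every }s\in2^m\}$$
cover $I$. An element $a\in K_m$ is in $I$ exactly when, for each $s\in2^m$, either $a_s$ is finite or $\bigcup a_s\in A$. By Lemma \ref{lem:ext}, each of these conditions agrees on $K_m$ with a set in $\Gamma\vee\BS2=\Gamma$. By stability, $[I]=\Gamma$.

Next suppose that an ideal $I$ on $\omega$ equals $P\cap\bigcup_nF_n$, with $P$ a $G_\delta$ set and each $F_n$ closed. For $s\subseteq m$, consider the compact set
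$$K_{n,m,s}=\{a: s\cup b\in F_n\text{ for all }b\subseteq a\setminus m\}.$$
The Baire category theorem in $\mathcal P(a)$ shows that each $a\in I$ lies in one of these sets. Conversely, if $a\in K_{n,m,s}$, then $I\cap\mathcal P(a\setminus m)$ is a dense $G_\delta$ subgroup of $\mathcal P(a\setminus m)$, so $a\in I$. Thus $I$ is $F_\sigma$, and its class is not $\BS2\wedge\BP2$.

The second statement follows from Lemma \ref{lem:suit} and \eqref{eq:abs}, using the ideals above for large classes, $\mathrm{Fin}$ for $\Q$, and the direct sum of $\mathrm{Fin}$ with $\mathcal P(\omega)$ for $\Q\times\C$.
\end{proof}

\section{Further directions and open questions}

\subsection{Beyond the Borel sets}
The proofs of Theorems \ref{thm:groups} and \ref{thm:top} use the Borel hypothesis only through determinacy, the Baire property, and Facts \ref{fact:W} and \ref{fact:Steel}. These are available for all sets in $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$, so the same proofs apply there to arbitrary separable metrizable groups. The proof of Theorem \ref{thm:eq} also uses Fact \ref{fact:L}, and we claim no such extension for it.

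\subsection{Restricting the examples}
The coset relations of Proposition \ref{prop:real} come from Borel groups which need not be Polishable. By \cite{HKL98}, many stable classes fail to occur for actions of closed subgroups of $S_\infty$.

\begin{question}
Which stable classes are potential classes of Borel orbit equivalence relations of Polish group actions?
\end{question}

Our construction of subgroups relies on an independent Cantor set, and it is not clear what should replace it in an arbitrary group.

\begin{question}
Does every uncountable Polish group have a subgroup of each stable class?
\end{question}

\end{document}
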